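\documentclass[11pt,reqno]{amsart}
\usepackage{amsfonts,amssymb}
\usepackage[margin=2.8cm,a4paper]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\X}{\mathbb X}
\newcommand{\M}{\mathbb M}
\newcommand{\bS}{\mathbb S}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\les}{\lesssim}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\allowdisplaybreaks

\begin{document}

\title[Compressible Navier-Stokes equations in the full critical range]
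{Well-posedness of the compressible Navier-Stokes equations in the full critical range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In terms of density and velocity, the barotropic compressible Navier-Stokes equations on $\R^d$, $d\geq2$, are known to be well-posed in $\X_p=\dot B^{d/p}_{p,1}\times\dot B^{-1+d/p}_{p,1}$ for $p<2d$ and ill-posed for $p\geq 2d$. We prove that in terms of density and momentum they are locally well-posed in $\X_p$, in the sense of Hadamard, for every $1\leq p<\infty$ and all data without vacuum. We also prove that this fails for $p=\infty$.

In fact the density needs no regularity. If it is only bounded above and below, and the momentum lies in a critical Besov space, we obtain existence, uniqueness and continuous dependence for any locally Lipschitz pressure law, again without smallness. The main tools are kernel bounds for the Lam\'e system with a transported density, a frequency envelope written in the time variable, and a difference estimate for the effective viscous flux along the flow.
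\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We study the initial value problem for a viscous barotropic fluid filling $\R^d$, $d\geq2$:
\begin{equation}\label{CNS}
\left\{
\begin{aligned}
&\partial_t\rho+\Div(\rho u)=0,\\
&\partial_t(\rho u)+\Div(\rho u\otimes u)+\nabla P(\rho)=\cA u,\\
&(\rho,\rho u)|_{t=0}=(\rho_0,m_0).
\end{aligned}\right.
\end{equation}
The Lam\'e operator $\cA=\mu\Delta+(\mu+\lambda)\nabla\Div$ has constant coefficients with $\mu>0$ and $\nu:=2\mu+\lambda>0$. The pressure $P:(0,\infty)\to\R$ need not be monotone, and we normalize it by $P(1)=0$. We write $a=\rho-1$, and $m=\rho u$ is the momentum. All uniqueness statements refer to the following class.

\begin{definition}[Solution]\label{defsol}
A solution on $[0,T]$ is a pair $(\rho,u)$ with $\rho>0$,
\[
\rho,\ \rho^{-1}\in L^\infty_TL^\infty,\qquad u\in L^2_TL^\infty\cap L^1_TW^{1,1}_{\rm loc},\qquad \Div u\in L^1_TL^\infty,
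\]
which satisfies \eqref{CNS}, including the initial condition, in the sense of distributions.
\end{definition}

Apart from the pressure, \eqref{CNS} is invariant under $(\rho,u)\mapsto(\rho,\iota u)(\iota^2t,\iota x)$, $\iota>0$. This leads to the critical spaces
\[
\X_p=\dot B^{d/p}_{p,1}\times\dot B^{-1+d/p}_{p,1}.
\]
The existing theory takes $(a_0,u_0)\in\X_p$. Existence and uniqueness for $p<2d$ are due to Danchin \cite{D2001,D2005,D2014}. Guo-Yang-Zhang \cite{GYZ} proved that the solution map is continuous in $\X_p$ for $1\leq p<2d$ and small $a_0$. Dong-Li-Li-Yang \cite{DLLY} recently removed the smallness for $1<p<2d$. Continuity fails for $p>2d$ by Chen-Miao-Zhang \cite{CMZ}, and for $p=2d$ by Iwabuchi-Ogawa \cite{IO}.

We show that the threshold $2d$ disappears when the momentum is measured in place of the velocity.

\begin{theorem}[Local well-posedness]\label{lwp}
Let $d\geq2$, $1\leq p<\infty$, and let $P$ be smooth. Every $(a_0,m_0)\in\X_p$ with $\inf(1+a_0)>0$ has a neighbourhood $U$ in $\X_p$ and a time $T>0$ such that \eqref{CNS} has a unique solution on $[0,T]$ for all data in $U$. The map which sends the data to $(a,m,\nabla u)$ is continuous from $U$ to
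\[
C([0,T];\X_p)\times L^1(0,T;\dot B^{d/p}_{p,1}).
\]
\end{theorem}

\begin{rem}
For $1\leq p<2d$ the product maps $\dot B^{d/p}_{p,1}\times\dot B^{-1+d/p}_{p,1}$ continuously to $\dot B^{-1+d/p}_{p,1}$. Then $(a,u)\mapsto(a,m)$ is a homeomorphism of the set of states without vacuum, so Theorem \ref{lwp} contains the Hadamard well-posedness proved in \cite{GYZ,DLLY}. For $p\geq2d$ this product law fails, and there is no conflict with \cite{CMZ,IO}.

Two earlier works point in this direction. Guo-Song-Yang \cite{GSY} used the momentum at low frequency to obtain global solutions for $d=3$ and $2\leq p<6$. For $d=1$, Danchin \cite{D2026} reaches all finite $p$ in mass Lagrangian coordinates.
\end{rem}

The range in Theorem \ref{lwp} is optimal, even if the density is only measured in $L^\infty$.

\begin{theorem}[Ill-posedness for $p=\infty$]\label{ill}
Let $d\geq2$ and let $P$ be smooth. There is $c>0$ with the following property. For every $\varepsilon>0$ there are $t\in(0,\varepsilon)$ and $m_0\in C_c^\infty$ with $\|m_0\|_{\dot B^{-1}_{\infty,1}}\leq\varepsilon$ such that the solution with data $(1,m_0)$ exists and is smooth on $[0,t]$, and $\|\rho(t)-1\|_{L^\infty}\geq c$.
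\end{theorem}

Our third result removes the regularity of the density altogether. Let
\[
\|f\|_{(p)}=\sup_{x\in\R^d}\|f\|_{L^p(B(x,1))},\qquad
\|m\|_{\M_p}=\sum_{j\geq-1}2^{j(-1+d/p)}\|\Delta_jm\|_{(p)},
\]
where $\Delta_j$ are the inhomogeneous dyadic blocks. For $d<p<\infty$ the space $\M_p$ contains $\dot B^{-1+d/q}_{q,1}$ for all $q\leq p$. It also contains $L^\infty$ and the Lorentz space $L^{d,1}$.

\begin{theorem}[Bounded density]\label{rough}
Let $2\leq d<p<\infty$, $\Lambda\geq1$, and let $P$ be locally Lipschitz. Every element of $\M_p$ has a neighbourhood $U$ and a time $T>0$ such that the following holds whenever $m_0\in U$ and $\rho_0$ is measurable with $\Lambda^{-1}\leq\rho_0\leq\Lambda$.
\begin{itemize}
\item[(i)] There is a solution on $[0,T]$ with $\rho\in C([0,T];L^1_{\rm loc})$ and $m\in C([0,T];\M_p)$.
\item[(ii)] It is the only solution, on $[0,T]$ or on any shorter interval $[0,T']$.
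\item[(iii)] If $(\rho_0^n,m_0^n)$ are such data and converge to $(\rho_0,m_0)$ in $L^1_{\rm loc}\times\M_p$, then $(\chi\rho^n,\chi m^n)\to(\chi\rho,\chi m)$ in $C([0,T];L^1\times\M_p)$ for every $\chi\in C_c^\infty$.
\end{itemize}
\end{theorem}

\begin{rem}
With a bounded density the velocity is in general only log-Lipschitz, which is the obstacle to uniqueness. Hoff \cite{H2006} assumed a Lipschitz velocity, together with a linear pressure or additional regularity of the density. Danchin-Fanelli-Paicu \cite{DFP} proved existence for densities close to a constant and subcritical velocities, and uniqueness for $d\geq2$ under striated regularity. Danchin-Mucha \cite{DM} obtained uniqueness for $H^1$ velocities on the torus when the pressure is linear. Pescatore-Violini \cite{PV} recently extended this to $C^1$ pressure laws on $\mathbb T^2$. The last two works allow vacuum, which we do not. Theorem \ref{rough} holds in every dimension and at critical regularity, and it needs no decay at infinity.
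\end{rem}

We now outline the proofs and indicate where their ingredients come from.

{\bf Kernel bounds.} The operator $\rho(\partial_t+b\cdot\nabla)-\cA$ has the smoothing of the heat operator up to one derivative on each side, provided that $\partial_t\rho+\Div(\rho b)=0$. The constants involve no modulus of continuity of $\rho$. We prove this by the compactness method of Avellaneda-Lin \cite{AL}. For time-independent scalar operators of this type see \cite{MN}.

{\bf Frequency envelope method.} We attach to $m_0$ an envelope in the sense of Tao \cite{Tao}, a tool brought to this problem in \cite{GYZ}. We read it as a function of time through $t=4^{-j}$. It controls the effective velocity of \cite{Has,DFP} and the material derivative of \cite{H1995}. For uniqueness we use duality, as in \cite{H2006}, and the argument of Yudovich \cite{Y}. We compare the two densities along their own flows, where they solve an ordinary differential equation. Szlenk \cite{Sz} exploited this for the compressible Stokes system. The equation is forced by the effective flux, whose difference we control with the test function of Lions \cite{L}.

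{\bf Lagrangian method.} Theorem \ref{lwp} follows the scheme of \cite{D2014}. The new point is an $L^1$ maximal regularity estimate, in the spirit of \cite{DG}, in which the density never multiplies a Besov space of negative order.

Section \ref{aux} contains the linear estimates. We prove Theorem \ref{rough} in Section \ref{secrough} and Theorem \ref{lwp} in Section \ref{seclag}. Theorem \ref{ill} is proved in the appendix, by a transfer from high to low frequency of the kind used in \cite{BP,W} for incompressible fluids.

\section{Auxiliary results}\label{aux}

We write $A\les B$ for $A\leq CB$, and $\|\cdot\|_\infty$ for the norm of $L^\infty(\R^d)$. We fix a nonnegative mollifier $\zeta_r$ supported in the ball $B_r$. Our conventions are $(\nabla u)_{ij}=\partial_ju_i$ and $(\Div M)_i=\partial_jM_{ij}$. Thus $\cA u=\Div\bS\nabla u$, where $\bS M=\mu M+(\mu+\lambda)(\operatorname{tr}M)I$. Plancherel's theorem gives, for Lipschitz weights $\chi$,
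\begin{equation}\label{garding}
-\int\cA z\cdot\chi^2z\geq\min\{\mu,\nu\}\int|\nabla(\chi z)|^2-C\int|\nabla\chi|^2|z|^2.
\end{equation}

For $1\leq p<\infty$ we put $\cB=\dot B^{d/p}_{p,1}$. We use the following facts from \cite[Chapter 2]{BCD}. The space $\cB$ is an algebra of bounded uniformly continuous functions. Its elements are multipliers of $\dot B^r_{p,1}$ for $0<r\leq d/p$. If $\Phi$ is smooth and $\Phi(0)=0$, then $f\mapsto\Phi(f)$ is Lipschitz on bounded subsets of $\cB$.

We call $(\rho,b)$ \emph{admissible} if $\rho$ and $b$ are smooth with bounded derivatives and
\[
\Lambda^{-1}\leq\rho\leq\Lambda,\qquad\partial_t\rho+\Div(\rho b)=0.
\]
We then set $\cL=\rho(\partial_t+b\cdot\nabla)-\cA$. In the next two statements the constants depend only on $d,\mu,\lambda,\Lambda$, and on $k$ where it appears. Let $Q_r=(-r^2,0]\times B_r$ and $[z]_r=|Q_r|^{-1/2}\|z\|_{L^2(Q_r)}$.

\begin{lemma}\label{local}
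Let $(\rho,b)$ be admissible with $|b|\leq1$, and let $z$ be a smooth solution of $\cL z=0$ in $Q_1$. Then $|z(0,0)|+|\nabla z(0,0)|\les[z]_1$. If $b=0$, then also $|\partial_t^kz(0,0)|\les[z]_1$ for every $k$.
\end{lemma}

\begin{proof}
Let $\cL z=f$, and let $\chi$ be a cutoff vanishing near the parabolic boundary. Testing with $\chi^2z$, and using the continuity equation and \eqref{garding}, we bound $\nabla z$ locally in $L^2$. With a smaller cutoff we have $|\rho\partial_t(\chi z)-\cA(\chi z)|\les|z|+|\nabla z|+|f|$, and we test with $\partial_t(\chi z)$. This gives
\begin{equation}\label{cacc}
\|(\nabla z,\partial_tz)\|_{L^2(Q_r)}\leq C_{r,R}\|(z,f)\|_{L^2(Q_R)},\qquad r<R\leq1.
\end{equation}

Suppose first that $b=f=0$. Here we allow $\rho=\rho(x)$ to be merely measurable, with $z\in H^1(Q_r)$ for all $r<1$. Then $\nabla^2z$ is locally in $L^2$, and \eqref{cacc} remains valid. Applying it repeatedly to backward difference quotients in time, we bound every $\partial_t^kz$ in $L^2(Q_{3/4})$, hence in $L^\infty_tL^2_x(Q_{3/4})$. We have $\cA\partial_t^kz=\rho\,\partial_t^{k+1}z$. Finitely many applications of the interior $W^{2,q}$ estimate for $\cA$ and of the Sobolev embedding therefore bound every $\partial_t^kz$ in $L^\infty_tC^{1,3/4}_x(Q_{1/2})$ by $C_k[z]_1$. This proves the last assertion. It also shows that $\ell(x)=z(0,0)+\nabla z(0,0)x$ satisfies
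\begin{equation}\label{static}
|\ell(0)|+|\nabla\ell|\leq C_1[z]_1,\qquad[z-\ell]_\theta\leq C_1\theta^{7/4}[z]_1\quad(\theta\leq\tfrac12).
\end{equation}

Fix $\theta\leq\frac12$ with $C_1\theta^{1/4}\leq\frac12$. We claim that there is $\delta\in(0,1)$ such that, if $\cL z=f$ with $|b|,|f|\leq\delta$ and $[z]_1\leq1$, then some affine function $\ell(x)$ satisfies
\begin{equation}\label{flat}
|\ell(0)|+|\nabla\ell|\leq C_1,\qquad[z-\ell]_\theta\leq\theta^{3/2}.
\end{equation}
Otherwise take counterexamples $(\rho_n,b_n,f_n,z_n)$ with $\delta=1/n$. By \eqref{cacc}, a subsequence of $z_n$ converges to some $z$, strongly in $L^2(Q_r)$ and weakly in $H^1(Q_r)$ for all $r<1$. We may assume that $\rho_n\to\rho$ weakly-$*$. Since $\partial_t\rho_n=-\Div(\rho_nb_n)$, the limit $\rho$ does not depend on $t$. Passing to the limit in
\[
\partial_t(\rho_nz_n)+\Div(\rho_nz_n\otimes b_n)-\cA z_n=f_n
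\]
gives $\rho\partial_tz=\cA z$. By \eqref{static}, $z_n$ satisfies \eqref{flat} for large $n$, a contradiction.

Now let $\cL z=0$ and $C_2=C_1/(1-\theta^{1/2})$. After a fixed parabolic dilation and a normalization we may assume that $|b|\leq\delta/(1+\Lambda C_2)$ and $[z]_1\leq1$. Starting from $\ell_0=0$, we construct affine functions $\ell_k$ with
\[
[z-\ell_k]_{\theta^k}\leq\theta^{3k/2},\qquad|\ell_k(0)|+|\nabla\ell_k|\leq C_1\sum_{0\leq i<k}\theta^{i/2}\leq C_2.
\]
Indeed, $\theta^{-3k/2}(z-\ell_k)(\theta^{2k}t,\theta^kx)$ solves an equation of the same form. Its drift is the dilate of $\theta^kb$ and its source is the dilate of $-\theta^{k/2}\rho\,b\cdot\nabla\ell_k$. Both are bounded by $\delta$. With $\ell$ given by \eqref{flat}, we put $\ell_{k+1}(x)=\ell_k(x)+\theta^{3k/2}\ell(\theta^{-k}x)$. The limit $\ell_\infty$ satisfies $[z-\ell_\infty]_{\theta^k}\les\theta^{3k/2}$. Hence $\ell_\infty(x)=z(0,0)+\nabla z(0,0)x$, and the lemma follows.
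\end{proof}

Let $\Gamma(t,s)m=z(t)$, where $\cL z=0$ and $\rho(s)z(s)=m$. Thus $\Gamma$ maps a momentum to a velocity, and solutions of $\cL z=f$ satisfy
\begin{equation}\label{duhamel}
z(t)=\Gamma(t,\tau)(\rho z)(\tau)+\int_\tau^t\Gamma(t,s)f(s)\,ds.
\end{equation}

\begin{prop}\label{kernel}
Let $(\rho,b)$ be admissible on $[s,t]\times\R^d$, with $|b|\leq(t-s)^{-1/2}$. For $i,j\in\{0,1\}$ the kernel of $\nabla^i\Gamma(t,s)\nabla^j$ is bounded by
\[
C(t-s)^{-\frac{d+i+j}2}e^{-|x-y|/\sqrt{t-s}}.
\]
If $b=0$, the kernel of $\partial_t^k\Gamma(t,s)$ obeys the same bound with $2k$ in place of $i+j$. In particular, for $t-s\leq1$ and $1\leq p\leq q\leq\infty$,
\begin{equation}\label{smooth}
\|\nabla^i\Gamma(t,s)\nabla^jf\|_{(q)}\les(t-s)^{-\frac{i+j}2-\frac d2(\frac1p-\frac1q)}\|f\|_{(p)}.
\end{equation}
\end{prop}

\begin{proof}
By scaling, let $s=0$ and $t=1$. If $\cL z=0$ and $\chi=e^{-|x-\cdot|}$, then \eqref{garding} gives $\frac d{dt}\int\rho\chi^2|z|^2\les\int\rho\chi^2|z|^2$. Together with Lemma \ref{local} this yields
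\[
|\nabla^i\Gamma(1,\tfrac12)m(x)|\les\|e^{-|x-\cdot|}m\|_{L^2}.
\]
So the kernel $k_1$ of $\nabla^i\Gamma(1,\frac12)$ satisfies $\|e^{|x-\cdot|}k_1(x,\cdot)\|_{L^2}\les1$. The same holds for $\partial_t^k\Gamma(1,\frac12)$ if $b=0$.

By the continuity equation, $\int\rho z\cdot\phi$ is constant in time whenever $\rho(\partial_t+b\cdot\nabla)\phi+\cA\phi=0$. Hence $\Gamma(\frac12,0)^*$ is the propagator of the time-reversed pair $(\rho,-b)$, which is admissible. So the kernel $k_2$ of $\Gamma(\frac12,0)\nabla^j$ satisfies $\|e^{|\cdot-y|}k_2(\cdot,y)\|_{L^2}\les1$. The pointwise bounds follow from $\Gamma(1,0)=\Gamma(1,\frac12)\rho(\frac12)\Gamma(\frac12,0)$ and the Cauchy-Schwarz inequality. Young's inequality on unit cubes then gives \eqref{smooth}.
\end{proof}

Next let $\rho=1+a$ be independent of time, with $a\in\cB$ and $\inf\rho>0$. The operator $\rho^{-1}\cA$ with domain $H^2$ is self-adjoint and nonpositive on $L^2(\rho\,dx)$. Put $E(t)=e^{t\rho^{-1}\cA}\rho^{-1}$ and
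\[
\cT_\rho(m_0,f)(t)=E(t)m_0+\int_0^tE(t-s)f(s)\,ds.
\]
Let $\cV_T$ be the Banach space with norm $\|v\|_{L^2_TL^\infty}+\|\nabla v\|_{L^1_T\cB}$.

\begin{prop}\label{maxreg}
Let $1\leq p<\infty$. Then $\cT_\rho$ extends to a bounded operator from $\dot B^{-1+d/p}_{p,1}\times L^1_T\dot B^{-1+d/p}_{p,1}$ to $\cV_T$. Its norm is controlled by $\|a\|_\cB$ and $\inf\rho$, independently of $T$. The function $v=\cT_\rho(m_0,f)$ satisfies
\begin{equation}\label{linmom}
\rho v(t)=m_0+\int_0^t(\cA v+f)\,ds,
\end{equation}
and it depends continuously in $\cV_T$ on $(a,m_0,f)$.
\end{prop}

\begin{proof}
If $\rho_n\to\rho$ uniformly, then $\rho_n^{-1}\cA z\to\rho^{-1}\cA z$ for $z\in H^2$. By the Trotter-Kato theorem, $E_n(t)\to E(t)$ strongly in $L^2$. Mollifying $\rho$, we see that $\partial_t^kE(t)$ obeys the kernel bounds of Proposition \ref{kernel}. In particular its norm on $L^p$ is $O(t^{-k})$. The operator $E(t)$ is symmetric on $L^2$ and extends to a map from $H^{-2}$ to $H^2$. Writing $\cK=\cA E$, we have
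\begin{equation}\label{ids}
\cK=\rho E',\qquad E\cA=E'\rho,\qquad\cK\cA=\rho E''\rho,\qquad\cA\rho^{-1}\cK=\cK\cA\rho^{-1}.
\end{equation}
We claim that for $-2<r<d/p$
\begin{equation}\label{Pr}
\int_0^\infty\|\cK(t)m\|_{\dot B^r_{p,1}}\,dt\les\|m\|_{\dot B^r_{p,1}},\qquad m\in H^{-2}\cap\dot B^r_{p,1}.
\end{equation}
For each $r$ it suffices to treat a single homogeneous block $m_j=\dot\Delta_jm$.

Write $m_j=\cA g$ with $\|g\|_{L^p}\les4^{-j}\|m_j\|_{L^p}$. By \eqref{ids},
\[
\|E(t)m_j\|_{L^p}+t\|\cK(t)m_j\|_{L^p}\les\min\{1,(4^jt)^{-1}\}\|m_j\|_{L^p}.
\]
The first term controls $\cK(t)m_j$ in $\dot B^{-2}_{p,\infty}$. For $-2<r<0$, interpolation gives
\[
\|\cK(t)m_j\|_{\dot B^r_{p,1}}\les t^{-1-r/2}\min\{1,(4^jt)^{-1}\}\|m_j\|_{L^p},
\]
and \eqref{Pr} follows by integration. For $0<r<d/p$, both $\rho$ and $\rho^{-1}$ are multipliers of $\dot B^r_{p,1}$, so $\|h\|_{\dot B^r_{p,1}}\sim\|\cA\rho^{-1}h\|_{\dot B^{r-2}_{p,1}}$. By the last identity in \eqref{ids}, the claim for $r-2$ then implies the claim for $r$. This covers every $r$ which is not an even integer. The remaining values follow by interpolation on each block.

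Let $v=E(t)m_0$ with $m_0$ in the dense class of Schwartz functions whose spectrum is compact and avoids the origin. Taking $r=-1+d/p$ in \eqref{Pr} bounds $\nabla v$ in $L^1_T\cB$. By \eqref{linmom} it also bounds $\rho v$ in $L^\infty_T\dot B^{-1}_{\infty,\infty}$. For every $R>0$ we have $|v\,(\zeta_R*\rho)-\zeta_R*(\rho v)|\les R\|\nabla v\|_\infty$ and $\|\zeta_R*(\rho v)\|_\infty\les R^{-1}\|\rho v\|_{\dot B^{-1}_{\infty,\infty}}$. Optimizing in $R$ gives
\[
\|v\|_\infty^2\les\|\rho v\|_{\dot B^{-1}_{\infty,\infty}}\|\nabla v\|_\infty.
\]
This proves the bound in $\cV_T$, and we extend it by density.

Let $a_n\to a$ in $\cB$, and keep $m_0$ in the dense class. Then $v_n(t)\to v(t)$ in $L^2$, and the kernel bounds give $|v_n(t,x)|\les(1+|x|)^{-d-1}$ on $[0,T]$. Hence $v_n\to v$ in $L^1_TL^p$. By \eqref{Pr}, $v_n$ is bounded in $L^1_T\dot B^{3/2+d/p}_{p,1}$. Interpolation gives $(v_n,\nabla v_n)\to(v,\nabla v)$ in $L^1_T\cB$. As $v_n$ is uniformly bounded, $v_n\to v$ in $\cV_T$. The uniform operator bounds extend this to all $m_0$ and give joint continuity.

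Finally, the term containing $f$ is a Bochner integral in $\cV_T$ of time translates of homogeneous solutions. Minkowski's inequality and dominated convergence complete the proof.
\end{proof}

The bound in our last lemma is a variant of \cite[Proposition A.1]{D2014}.

\begin{lemma}\label{comp}
Let $1\leq p<\infty$. There is $r_0>0$ such that, if $X={\rm id}+\xi$ with $\xi\in L^\infty$ and $\|\nabla\xi\|_\cB\leq r_0$, then $X$ is a bi-Lipschitz diffeomorphism and $\|f\circ X^{-1}\|_\cB\les\|f\|_\cB$. If $X_n$ are such maps, $X_n\to X$ uniformly and $f_n\to f$ in $\cB$, then $f_n\circ X_n^{-1}\to f\circ X^{-1}$ in $\cB$.
\end{lemma}

\begin{proof}
For small $r_0$ we have $\|\nabla\xi\|_\infty\leq\frac12$, and $\|(\nabla X)^{-1}-I\|_\cB\leq1$ by a Neumann series. Composition with $X^{-1}$ preserves $\|f\|_{L^p}$ and $\|\nabla f\|_{L^p}$ up to constants. By interpolation it is bounded for the norm of $\dot B^r_{p,1}$ when $0<r<1$. The identity $\nabla(f\circ X^{-1})=(\nabla f(\nabla X)^{-1})\circ X^{-1}$ carries the bound from $r$ to $r+1$ if $0<r\leq d/p$. Interpolating again, we have it on $L^p\cap\dot B^r_{p,1}$ for all $0<r<1+d/p$, and on $\cB$ by density.

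For the convergence we may therefore assume that $f_n=f\in C_c^\infty$. Then $f\circ X_n^{-1}$ converges in $L^p$ and is bounded in $\dot B^{1/2+d/p}_{p,1}$, so it converges in $\cB$.
\end{proof}

\section{Frequency envelope method: bounded density}\label{secrough}

This section proves Theorem \ref{rough} in four steps. Fix $d<p<\infty$ and put
\[
\sigma=\frac d{2p}\in(0,\tfrac12),\qquad\beta=\tfrac12\min\{\sigma,\tfrac12-\sigma\}.
\]

\begin{definition}
An \emph{envelope} is a function $\omega$ on $(0,1]$ such that $\omega(t)\geq t^\beta$, $t^\beta\omega(t)$ is nondecreasing, $t^{-\beta}\omega(t)$ is nonincreasing, and $\Omega(t):=\int_0^t\omega(s)\frac{ds}s<\infty$. We say that $m$ \emph{lies under} $\omega$ if for every $t\in(0,1]$ there is a decomposition
\begin{equation}\label{under}
m=f_t+\Div g_t,\qquad t^{\frac12-\sigma}\|f_t\|_{(p)}+t^{-\sigma}\|g_t\|_{(p)}\leq\omega(t).
\end{equation}
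\end{definition}

The monotonicity implies $\omega(t)\leq\Omega(t)$. Let $c_j(m)=2^{j(-1+d/p)}\|\Delta_jm\|_{(p)}$. If $c_j(m)\leq c_j$ with $(c_j)\in\ell^1$, then the choice $f_t=\sum_{4^jt\leq1}\Delta_jm$ shows that $m$ lies under the envelope
\begin{equation}\label{env}
\omega(t)=t^\beta+C\sum_{j\geq-1}c_j\min\{(4^jt)^\beta,(4^jt)^{-\beta}\},
\end{equation}
for which $\Omega(T)\les T^\beta+\sum_jc_j$. Conversely, \eqref{under} gives the summable bounds $c_j(m)\les\omega(4^{-j-1})$.

We shall use the material derivative, the stress and the effective flux:
\[
D=\partial_t+u\cdot\nabla,\qquad\dot u=Du,\qquad\Sigma=\bS\nabla u-P(\rho)I,\qquad F=\nu\Div u-P(\rho).
\]
The momentum equation gives
\begin{equation}\label{mom}
m(t)=m_0+\Div G(t),\qquad G(t)=\int_0^t(\Sigma-\rho u\otimes u)\,ds.
\end{equation}

\medskip
{\bf Step 1.} A priori estimates.

Let $P$ be smooth, $(a_0,u_0)\in H^\infty$ and $\inf\rho_0>0$. The classical $H^k$ energy method gives a maximal solution $(a,u)\in C^\infty([0,T^*);H^\infty)$. It can be continued as long as $\rho^{\pm1}$, $\nabla\rho$, $u$ and $\nabla u$ stay bounded. Indeed, under these bounds \eqref{garding} with $\chi=\rho^{-1/2}$ and the Moser inequalities yield
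\[
\tfrac d{dt}\|(a,u)\|_{H^k}^2+c\|\nabla u\|_{H^k}^2\leq C_k\|(a,u)\|_{H^k}^2.
\]

\begin{prop}\label{apriori}
There is $\varepsilon_0>0$ with the following property. Suppose in addition that $\Lambda^{-1}\leq\rho_0\leq\Lambda$, that $m_0$ lies under $\omega$, and that $\Omega(T)\leq\varepsilon_0$. Then $T^*>T$, and on $(0,T]$
\begin{equation}\label{R1}
\begin{gathered}
(2\Lambda)^{-1}\leq\rho\leq2\Lambda,\\
t^{\frac12}\|u\|_\infty+t\|\Div u\|_\infty+t^{\frac12-\sigma}\|u\|_{(p)}+t^{1-\sigma}\|\nabla u\|_{(p)}\les\omega(t).
\end{gathered}
\end{equation}
Moreover, for every $\eta\in(0,\frac12]$ we can write $\dot u=A_\eta+B_\eta$ with
\begin{equation}\label{R2}
\|A_\eta\|_\infty+\eta^{-1}\|B_\eta\|_\infty\les t^{-\frac32}\omega(t),\qquad\|\nabla A_\eta\|_{(p)}\les|\log\eta|\,t^{\sigma-2}\omega(t).
\end{equation}
All constants depend only on $d,p,\mu,\lambda,\Lambda$ and the Lipschitz constant of $P$ on $[(2\Lambda)^{-1},2\Lambda]$.
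\end{prop}

\begin{proof}
We work on an interval where $(2\Lambda)^{-1}\leq\rho\leq2\Lambda$, and use $\cL$ and $\Gamma$ with $b=u$. Put
\[
w=\nu^{-1}\nabla(\Delta-1)^{-1}P(\rho),\qquad v=u-w.
\]
The operator $\nabla^2(\Delta-1)^{-1}$ is bounded for $\|\cdot\|_{(q)}$, $1<q<\infty$, since it is a singular integral with exponentially decaying kernel. Also $\nu\Div w=P+(\Delta-1)^{-1}P$. Hence
\begin{equation}\label{w}
\|w\|_\infty+\|\Div w\|_\infty+\|\nabla w\|_{(2p)}\les1.
\end{equation}
From $\cA w=\nabla P+\nu w$ and $\partial_tP=-\Div(Pu)+(P-\rho P')\Div u$ we get
\begin{equation}\label{veq}
\cL v=f:=\nu w-\rho Dw,\qquad\|f\|_{(p)}\les1+\|u\|_\infty+\|\Div u\|_\infty.
\end{equation}

Define
\[
\Theta(t)=t^{\frac12}\|v\|_\infty+t\|\nabla v\|_\infty+t^{\frac12-\sigma}\|v\|_{(p)}+t^{1-\sigma}\|\nabla v\|_{(p)}.
\]
The quotient $\Theta/\omega$ is continuous and tends to $0$ as $t\to0$. Assume that $\Theta\leq2K\omega$ up to time $t\leq T$, where $K\geq1$ and $K\varepsilon_0\leq1$. By \eqref{w}, the second line of \eqref{R1} holds with constant $CK$. For $\kappa\in(0,\frac12)$ it follows that
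\[
\|G(\kappa t)\|_{(p)}\les K\int_0^{\kappa t}\omega(s)s^{\sigma-1}ds\les K\kappa^{\sigma-\beta}t^\sigma\omega(t),\qquad
\sup_{[\kappa t,t]}\|f\|_{(p)}\les K\kappa^{-2}t^{-1}\omega(t).
\]
On $[\kappa t,t]$ we have $\sqrt t\,|u|\les K\kappa^{-1/2}\varepsilon_0$, so Proposition \ref{kernel} applies there if $\varepsilon_0$ is small. By \eqref{duhamel} and \eqref{mom},
\[
v(t)=\Gamma(t,\kappa t)\big[f_t+\Div(g_t+G(\kappa t))-(\rho w)(\kappa t)\big]+\int_{\kappa t}^t\Gamma(t,s)f(s)\,ds.
\]
Since $t-\kappa t\geq t/2$ and $\frac12+\sigma<1$, \eqref{smooth} gives
\[
\Theta(t)\leq C_0\,\omega(t)\big(1+K\kappa^{\sigma-\beta}+K\kappa^{-2}t^{\frac12-\sigma}\big),
\]
where $C_0\geq1$ is independent of $K$ and $\kappa$. We choose $K=3C_0$, then $\kappa$ with $K\kappa^{\sigma-\beta}\leq1$, and finally $\varepsilon_0$ small. As $t^\beta\leq\varepsilon_0$, we obtain $\Theta\leq K\omega$. Also $\int_0^t\|\Div u\|_\infty\les K\varepsilon_0$, which strictly improves the bounds on $\rho$. By continuity, \eqref{R1} holds for all $t\leq T$ with $t<T^*$.

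Next apply $\partial_t+\Div(u\,\cdot)$ to $\rho\dot u=\Div\Sigma$. This gives
\[
\rho D\dot u_i=\partial_j\big(D\Sigma_{ij}+\Sigma_{ij}\Div u-\Sigma_{ik}\partial_ku_j\big),\qquad
D\Sigma=\bS\big(\nabla\dot u-(\nabla u)^2\big)+\rho P'(\Div u)I.
\]
Thus $\cL\dot u=\Div H$ with $|H|\les1+|\nabla u|^2$. By \eqref{w},
\[
\|H\|_{(p)}\les1+\|\nabla v\|_\infty\|\nabla v\|_{(p)}\les t^{\sigma-2}\omega(t),\qquad\|\Sigma\|_{(p)}\les t^{\sigma-1}\omega(t).
\]
Define $h$ by $h^{\frac12-\sigma}=\eta$, and split the formula \eqref{duhamel} for $\dot u$ into
\[
A_\eta=\Gamma(t,\tfrac t2)\Div\Sigma(\tfrac t2)+\int_{t/2}^{t-ht}\Gamma(t,s)\Div H\,ds,\qquad
B_\eta=\int_{t-ht}^t\Gamma(t,s)\Div H\,ds.
\]
Then \eqref{R2} follows from \eqref{smooth}.

Suppose that $T^*\leq T$. On $[T^*/2,T^*)$ the functions $u$, $\nabla v$ and $F$ are bounded. By \eqref{R2} and Morrey's inequality, $\dot u$ is bounded in $C^\alpha$ for some $\alpha>0$. Let $M(t)=2+\|\nabla\log\rho\|_\infty$. Since $\|\Delta_j\nabla w\|_\infty\les\min\{1,2^{-j}M\}$, we have $\|\nabla u\|_\infty\les\log M$. The Schauder estimate for $\Delta F=\Div(\rho\dot u)$ gives $\|\nabla F\|_\infty\les M$. Differentiating
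\begin{equation}\label{logrho}
\nu D\log\rho=-P(\rho)-F,
\end{equation}
we find $M(t)\leq M(T^*/2)+C\int_{T^*/2}^tM\log M$. So $\nabla\rho$ and $\nabla u$ stay bounded, which contradicts the maximality of $T^*$.
\end{proof}

Any solution obeying \eqref{R1} and \eqref{R2} also satisfies, for $\eta\in(0,\frac12]$,
\begin{equation}\label{R3}
\frac{|u(t,x)-u(t,x')|}{\sqrt t}+|F(t,x)-F(t,x')|\les\frac{\omega(t)}t\Big(|\log\eta|\frac{|x-x'|}{\sqrt t}+\eta\Big).
\end{equation}
To see this, let $h(y)$ be either $\sqrt t\,u(t,\sqrt ty)/\omega(t)$ or $tF(t,\sqrt ty)/\omega(t)$. Then $h$ is bounded. The equations $\cA u=\nabla P+\rho\dot u$ and $\Delta F=\Div(\rho\dot u)$ give $\|\Delta_jh\|_\infty\les2^{-j}$. Splitting the sum over $j$ at $2^{-j}=\eta$ yields \eqref{R3}.

\medskip
{\bf Step 2.} Compactness and existence.

We recall from \cite{DL} that a velocity as in Definition \ref{defsol} has a unique regular flow $X$. It is almost everywhere invertible, with Jacobian $J=\exp\int_0^t\Div u(s,X(s))\,ds$. The unique bounded solution of the continuity equation is the push-forward of its initial value by $X$. In particular $\bar\rho:=\rho\circ X$ equals $\rho_0/J$, and \eqref{logrho} holds in the form
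\begin{equation}\label{ode}
\nu\log\bar\rho(t)=\nu\log\rho_0-\int_0^t\big(P(\bar\rho(s))+F(s,X(s))\big)\,ds.
\end{equation}

\begin{lemma}\label{compact}
Let $(\rho^n,u^n)$ be solutions on $[0,T]$ which satisfy \eqref{R1} and \eqref{R2} uniformly. Suppose that their pressure laws $P^n$ are uniformly Lipschitz and converge uniformly to $P$ on $[(2\Lambda)^{-1},2\Lambda]$. Suppose also that $\rho_0^n\to\rho_0$ in $L^1_{\rm loc}$ and $m_0^n\to m_0$ as distributions. Then a subsequence converges in $C([0,T];L^1_{\rm loc})\times L^2_TL^\infty_{\rm loc}$ to a solution with data $(\rho_0,m_0)$ which satisfies \eqref{R1} and \eqref{R2}.
\end{lemma}

\begin{proof}
We extract subsequences freely. Away from $t=0$, $u^n$ is bounded and equicontinuous in $x$, and $\partial_tu^n=\dot u^n-u^n\cdot\nabla u^n$ is bounded in $\|\cdot\|_{(p)}$. Hence $u^n\to u$ locally uniformly on $(0,T]\times\R^d$, and in $L^2_TL^\infty_{\rm loc}$ by \eqref{R1}. By \eqref{R3} these fields are log-Lipschitz with the integrable constant $C\omega(t)/t$. Osgood's lemma shows that the flows $X^n$ and their inverses converge locally uniformly.

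We may assume that $F^n$ converges weakly-$*$ away from $t=0$. Then $\int_0^tF^n(s,X^n(s,y))\,ds$ converges for every $y$, uniformly in $t$. Indeed, this is true with $\zeta_r*F^n$ in place of $F^n$. By \eqref{R3} and $|F^n|\les\omega(t)/t$, the error tends to $0$ with $r$, uniformly in $n$.

We may also assume that $\rho_0^n\to\rho_0$ almost everywhere. By \eqref{ode} and Gronwall's lemma, $\bar\rho^n(\cdot,y)$ is a Cauchy sequence in $C([0,T])$ for almost every $y$. So $\bar\rho^n$ converges in $C([0,T];L^1_{\rm loc})$. We approximate its limit by continuous functions and use the uniform bounds on the Jacobians. It follows that $\rho^n=\bar\rho^n\circ(X^n)^{-1}$ converges in the same space. We can now pass to the limit in \eqref{CNS}. The bounds \eqref{R1} and \eqref{R2} are preserved under weak limits.
\end{proof}

Let $\Lambda^{-1}\leq\rho_0\leq\Lambda$, and let $m_0$ lie under $\omega$. Take $\chi\in C_c^\infty$ with $0\leq\chi\leq1$ and $\chi=1$ near $0$. Mollify $P$, keeping $P(1)=0$, and put
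\[
\rho_0^n=1+\chi(\cdot/n)(\zeta_{1/n}*\rho_0-1),\qquad m_0^n=\chi(\cdot/n)(\zeta_{1/n}*m_0).
\]
Then $m_0^n$ lies under $C\omega$. Proposition \ref{apriori} and Lemma \ref{compact} give a solution on $[0,T]$ satisfying \eqref{R1} and \eqref{R2}, provided that
\begin{equation}\label{time}
\Omega(T)<\varepsilon_1:=\varepsilon_0/C.
\end{equation}
For the envelope \eqref{env} with $c_j=c_j(m_0)$, condition \eqref{time} defines an open set $U\subset\M_p$. Any given momentum belongs to $U$ if $T$ is small.

\medskip
{\bf Step 3.} Difference estimates and uniqueness.

\begin{prop}\label{unique}
Let $(\rho_1,u_1)$ and $(\rho_2,u_2)$ be solutions on $[0,T]$ with the same data. If the second satisfies \eqref{R1} and \eqref{R2}, then they coincide.
\end{prop}

\begin{proof}
It suffices to prove this on a short interval $[0,T_0]$. Indeed, $\rho_i$ and $m_i$ are weakly continuous in time. If the second solution is restarted at a positive time, it satisfies \eqref{R1} and \eqref{R2} with $\omega(t)=Ct^\beta$. Below, constants may depend on the two solutions, but not on $t$, $\eta$ or small $T_0$.

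Write $\delta f=f_1-f_2$, $D_1=\partial_t+u_1\cdot\nabla$ and $\|f\|_\pm=\|e^{\pm\langle x\rangle/2}f\|_{L^2}$, where $\langle x\rangle=(1+|x|^2)^{1/2}$. Define
\begin{align*}
Z(t)&=\Big(\int_0^t\|\delta u\|_-^2\,ds\Big)^{1/2}+\sup_{0<s\leq t}s^{-1/2}\|\delta X(s)\|_-,\\
\cE(t)&=\Omega(T_0)Z(t)+\eta+|\log\eta|\int_0^tZ(s)\,\omega(s)\frac{ds}s.
\end{align*}
Both are finite because $u_i\in L^2_TL^\infty$. We shall prove that $Z\les\cE$. Note that $\sqrt{T_0}$ and $(\int_0^{T_0}\omega^2\frac{ds}s)^{1/2}$ are at most $\Omega(T_0)$.

\emph{(a) Density and pressure in a negative norm.} For $\Phi(\rho)=\rho$ or $\Phi=P$ we have
\[
\int\Phi(\rho_i)\psi\,dx=\int\frac{\Phi(\bar\rho_i)}{\bar\rho_i}\,\psi(X_i)\,\rho_0\,dy.
\]
The flows have bounded displacement, and their Jacobians are bounded above and below. As in \cite{CD}, we use the inequality
\[
|\psi(X_1)-\psi(X_2)|\les|\delta X|\big((\mathcal M\nabla\psi)(X_1)+(\mathcal M\nabla\psi)(X_2)\big).
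\]
Here $\mathcal M$ is the maximal function over balls of bounded radius, which is bounded for $\|\cdot\|_+$. At time $s$ we obtain
\begin{equation}\label{neg}
\Big|\int\delta\rho\,\psi\Big|\les\sqrt s\,Z(s)\|\nabla\psi\|_+,\qquad
\Big|\int\delta P\,\psi\Big|\les\sqrt s\,Z(s)\|\nabla\psi\|_++\|\delta\bar\rho\|_-\|\psi\|_+.
\end{equation}
Put $N_s(h)=\|h\|_++\sqrt s\,\|\nabla h\|_+$. The H\"older and Gagliardo-Nirenberg inequalities on unit cubes give $\|gh\|_+\les s^{-\sigma}\|g\|_{(p)}N_s(h)$. By \eqref{R1} and \eqref{R2},
\begin{equation}\label{mult}
N_s(u_2h)+\sqrt s\,\|h\nabla u_2\|_+\les\frac{\omega(s)}{\sqrt s}N_s(h),\qquad
N_s(A_\eta h)\les|\log\eta|\frac{\omega(s)}{s^{3/2}}N_s(h).
\end{equation}

\emph{(b) The difference of the momentum equations.} Let $\cW_t$ be the space of $\phi$ such that $\|\phi\|_+$, $\|\partial_s\phi\|_+$ and $\|\nabla^2\phi\|_+$ are in $L^2(0,t)$. On it we use the weaker norm
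\[
\tn\phi=\sup_{s\leq t}\big(\|\phi\|_++\|\nabla\phi\|_+\big)+\Big(\int_0^t\|\partial_s\phi\|_+^2\,ds\Big)^{1/2}.
\]
We claim that for almost every $t$ and all $\phi\in\cW_t$,
\begin{equation}\label{key}
\begin{aligned}
\Big|\int_0^t\!\!\int\big(\delta u\cdot(\rho_1D_1\phi&+\cA\phi)+\delta P\Div\phi\big)\Big|\\
&\les\cE(t)\tn\phi+\big(\|\delta u(t)\|_-+t^{-1/2}Z(t)\big)\|\phi(t)\|_+.
\end{aligned}
\end{equation}
By density we take $\phi$ smooth and compactly supported. Subtract the two weak formulations and use $\delta m=\rho_1\delta u+\delta\rho\,u_2$. The integral in \eqref{key} then equals $\int(\rho_1\delta u\cdot\phi)(t)-R(\phi)$, where
\[
R(\phi)=\int_0^t\!\!\int u_2\cdot(\delta\rho\,\partial_s\phi+\delta m\cdot\nabla\phi)-\int(\delta\rho\,u_2\cdot\phi)(t).
\]
We split $\phi=\phi^\flat+\phi^\sharp$ at the parabolic scale, with $\phi^\flat(s)=\zeta_{\sqrt s}*\phi(s)$. Then
\begin{gather*}
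N_s(\phi^\flat)\les\|\phi\|_+,\qquad N_s(\nabla\phi^\flat)+s^{-1/2}N_s(\phi^\sharp)\les\|\nabla\phi\|_+,\\
N_s(\partial_s\phi^\flat)\les\|\partial_s\phi\|_++s^{-1/2}\|\nabla\phi\|_+.
\end{gather*}
By \eqref{neg} and \eqref{mult}, the boundary term in $R(\phi^\flat)$ is at most $Ct^{-1/2}Z(t)\|\phi(t)\|_+$. The remaining part of $R(\phi^\flat)$ is bounded by a constant times
\[
\int_0^t\Big(\frac\omega{\sqrt s}\big(Z\|\partial_s\phi\|_++\|\delta u\|_-\|\nabla\phi\|_+\big)+\frac{\omega+\omega^2}sZ\|\nabla\phi\|_+\Big)ds\les\cE(t)\tn\phi.
\]
For the other part, test $\partial_s\delta\rho+\Div\delta m=0$ with $u_2\cdot\phi^\sharp$ on $[\tau,t]$. This is legitimate because $u_2$ is locally $W^{1,p}$ in $(s,x)$ for $s>0$. The boundary term at $\tau$ is $O(\omega(\tau))$. Letting $\tau\to0$, we get
\[
R(\phi^\sharp)=-\int_0^t\!\!\int\phi^\sharp\cdot\big(\delta\rho\,(A_\eta+B_\eta)+\rho_1\delta u\cdot\nabla u_2\big).
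\]
For the term with $B_\eta$ we only use $\|\delta\rho\|_-\les1$. Then \eqref{R2}, \eqref{neg} and \eqref{mult} give
\[
|R(\phi^\sharp)|\les\int_0^t\Big(\frac\omega s\big(|\log\eta|Z+\eta\big)+\frac\omega{\sqrt s}\|\delta u\|_-\Big)\|\nabla\phi\|_+\,ds\les\cE(t)\tn\phi.
\]
This proves \eqref{key}.

\emph{(c) The effective flux along the flow.} Let $g_0$ be bounded and compactly supported, with $\|g_0\|_+\leq1$. Let $g(s)$ be its push-forward by $X_1(s)$. Then $\|g\|_+\les1$ and $\partial_sg+\Div(gu_1)=0$. Put
\[
q=(\Delta-1)^{-1}(\zeta_r*g),\qquad\phi=\nabla q\in\cW_t.
\]
The operators $\nabla^k(\Delta-1)^{-1}$, $k\leq2$, are bounded for $\|\cdot\|_+$, because their kernels are $O(e^{-|x|})$ at infinity. Therefore $\|(q,\phi,\nabla\phi)\|_+\les1$ and $\|\partial_s\phi\|_+\les\|u_1\|_\infty$, uniformly in $r\leq1$. In particular $\tn\phi\les1$ and $|\int_0^t\!\int\delta u\cdot\rho_1D_1\phi|\les Z(t)$. Since $\cA\phi=\nu\nabla\Div\phi$ and $\Div\phi=\zeta_r*g+q$,
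\[
\int\big(\delta u\cdot\cA\phi+\delta P\Div\phi\big)=-\int\delta F\,(\zeta_r*g)+\int\big(\nu\,\delta u\cdot\nabla q+\delta P\,q\big).
\]
We insert this in \eqref{key}, use \eqref{neg}, and let $r\to0$. We have $\int\delta F\,g\,dx=\int\delta F(X_1)\,g_0\,dy$. Taking the supremum over $g_0$, we obtain
\[
\Big\|\int_0^t\delta F(s,X_1(s))\,ds\Big\|_-\les\cE(t)+\|\delta u(t)\|_-+t^{-1/2}Z(t)+\int_0^t\|\delta\bar\rho\|_-\,ds.
\]
By \eqref{R3}, $\int_0^t\|F_2(X_1)-F_2(X_2)\|_-\,ds\les\cE(t)$. In view of \eqref{ode}, the right side of the last display therefore also bounds $\|\delta\bar\rho(t)\|_-$. Gronwall's lemma gives
\begin{equation}\label{drho}
\int_0^t\|\delta\bar\rho\|_-\,ds\les t\,\cE(t)+\sqrt t\,Z(t)\les\cE(t).
\end{equation}

\emph{(d) The velocity and the flow.} If $T_0$ is small, the backward problem
\[
\rho_1D_1\phi+\cA\phi=e^{-\langle x\rangle}\delta u,\qquad\phi(t)=0
\]
has a solution $\phi\in\cW_t$ with
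\[
\tn\phi^2+\int_0^t\|\nabla^2\phi\|_+^2\,ds\les\int_0^t\|\delta u\|_-^2\,ds.
\]
Indeed, for $\rho_1\partial_s+\cA$ without weight, the corresponding estimate follows by testing with $\partial_s\phi$. It uses only the bounds on $\rho_1$, so solvability follows by the method of continuity. The drift and the terms produced by conjugation with $e^{\langle x\rangle/2}$ are perturbations of size $O(\|u_1\|_{L^2(0,T_0;L^\infty)}+\sqrt{T_0})$.

With this $\phi$, the estimates \eqref{key}, \eqref{neg} and \eqref{drho} give $(\int_0^t\|\delta u\|_-^2)^{1/2}\les\cE(t)$. This holds for almost every $t$, hence for all $t$ by monotonicity. Next, $\partial_s\delta X=\delta u(X_1)+u_2(X_1)-u_2(X_2)$. By \eqref{R3},
\[
\|\delta X(t)\|_-\les\int_0^t\Big(\|\delta u\|_-+\frac\omega{\sqrt s}\big(|\log\eta|Z+\eta\big)\Big)ds\les\sqrt t\,\cE(t).
\]
Thus $Z\les\cE$. For small $T_0$ we absorb the term $\Omega(T_0)Z$, and Gronwall's lemma gives $Z(T_0)\leq C\eta^{1-C\Omega(T_0)}$. We take $C\Omega(T_0)<1$ and let $\eta\to0$. Then $Z(T_0)=0$, and $\delta\rho=0$ by \eqref{neg}.
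\end{proof}

{\bf Step 4.} Persistence of the envelope and continuity.

We claim that $m(t)$ lies under $C\omega$ for all $t\in[0,T]$. At a scale $\tau\geq t$ this follows from \eqref{mom}, since $\|G(t)\|_{(p)}\les t^\sigma\omega(t)\leq\tau^\sigma\omega(\tau)$. At a scale $\tau<t$ it follows from
\[
\tau^{\frac12-\sigma}\|m(t)\|_{(p)}\les(\tau/t)^{\frac12-\sigma}\omega(t)\leq\omega(\tau).
\]
So $c_j(m(t))$ has a summable bound independent of $t$. Each $\Delta_jm(t)$ is continuous in $t$ for $\|\cdot\|_{(p)}$, by \eqref{mom}. Hence $m\in C([0,T];\M_p)$. This completes the proof of (i) and (ii).

Now let the data be as in (iii). Every subsequence has a further subsequence for which $\sum_n\|m_0^n-m_0\|_{\M_p}$ is as small as we like. The envelope \eqref{env} with
\[
c_j=c_j(m_0)+\sum_nc_j(m_0^n-m_0)
\]
then satisfies \eqref{time}, and all the $m_0^n$ lie under it. By uniqueness, the solutions obey \eqref{R1} and \eqref{R2} with this common envelope. Lemma \ref{compact} and Proposition \ref{unique} show that $(\rho^n,u^n)\to(\rho,u)$ in $C([0,T];L^1_{\rm loc})\times L^2_TL^\infty_{\rm loc}$. By \eqref{mom}, $\sup_tc_j(\chi m^n(t)-\chi m(t))\to0$ for each $j$. All the $\chi m^n(t)$ lie under $C_\chi\omega$, so we can sum over $j$ by dominated convergence. This proves Theorem \ref{rough}.

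\section{Lagrangian method: \texorpdfstring{$1\leq p<\infty$}{all finite p}}\label{seclag}

We now prove Theorem \ref{lwp}. Uniqueness follows from Theorem \ref{rough}, because $\dot B^{-1+d/p}_{p,1}\subset\M_q$ for $q>\max\{p,d\}$. Indeed, that theorem can be applied again from any time at which a solution agrees with the one constructed below.

\medskip
{\bf Step 1.} The fixed point.

For $\bar u\in\cV_T$ put $X(t,y)=y+\int_0^t\bar u(s,y)\,ds$ and $J=\det\nabla X$. In these coordinates the density is $\rho_0/J$. By the Piola identity, the momentum equation becomes
\begin{equation}\label{lag}
\partial_t(\rho_0\bar u)-\cA\bar u=\Div\cN,\qquad\rho_0\bar u|_{t=0}=m_0,
\end{equation}
where
\[
\cN=\cN(a_0,\bar u)=J\big[\bS(\nabla\bar u\,(\nabla X)^{-1})-P(\rho_0/J)I\big](\nabla X)^{-\mathsf T}-\bS\nabla\bar u.
\]
Restrict $a_0$ to a bounded neighbourhood of the given datum on which $\rho_0$ is uniformly positive. Consider the closed set $\{\|\nabla\bar u\|_{L^1_T\cB}\leq r\}\subset\cV_T$, with $r\leq r_0$ small. There $(\nabla X)^{\pm1}-I$ and $J^{\pm1}-1$ are $O(r)$ in $C([0,T];\cB)$, and they are Lipschitz functions of $\nabla\bar u\in L^1_T\cB$. The algebra and composition properties of $\cB$ give
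\begin{equation}\label{N}
\begin{gathered}
\|\cN(a_0,\bar u)\|_{L^1_T\cB}\les r^2+T,\\
\|\cN(a_0,\bar u)-\cN(a_0',\bar u')\|_{L^1_T\cB}\les(r+T)\|\bar u-\bar u'\|_{\cV_T}+T\|a_0-a_0'\|_\cB.
\end{gathered}
\end{equation}
Fix $r$ small. By Proposition \ref{maxreg} there are $T\leq r^2$ and a neighbourhood $U$ of the datum on which $\|\nabla\cT_{\rho_0}(m_0,0)\|_{L^1_T\cB}\leq r/2$. Then
\[
\bar u\mapsto\cT_{\rho_0}\big(m_0,\Div\cN(a_0,\bar u)\big)
\]
maps the closed set to itself and is a contraction, uniformly on $U$. For fixed $\bar u$ it is continuous in the data, again by Proposition \ref{maxreg}. So its fixed point $\bar u\in\cV_T$, which solves \eqref{lag}, depends continuously on the data.

\medskip
{\bf Step 2.} Return to the Eulerian coordinates.

Put $u=\bar u\circ X^{-1}$ and $\rho=(\rho_0/J)\circ X^{-1}$. Testing $\partial_t\rho_0=0$ and \eqref{lag} with $\varphi(t,X(t,y))$ shows that $(\rho,u)$ is a solution in the sense of Definition \ref{defsol}. By \eqref{linmom} we have $\rho_0\bar u=\Div\Psi$, where
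\[
\Psi=\nabla\Delta^{-1}m_0+\int_0^t(\bS\nabla\bar u+\cN)\,ds\in C([0,T];\cB).
\]
The chain rule and the Piola identity give
\begin{gather*}
a=(\rho_0/J-1)\circ X^{-1},\qquad m=\Div\big[(J^{-1}\Psi(\nabla X)^{\mathsf T})\circ X^{-1}\big],\\
\nabla u=(\nabla\bar u\,(\nabla X)^{-1})\circ X^{-1}.
\end{gather*}
The three functions composed with $X^{-1}$ depend continuously on the data, the first two in $C([0,T];\cB)$ and the third in $L^1_T\cB$. Also $X-{\rm id}$ depends continuously on the data in $C([0,T];L^\infty)$. By Lemma \ref{comp}, $(a(t),m(t))\in\X_p$ is jointly continuous in $t$ and the data. As $[0,T]$ is compact, this is continuity with values in $C([0,T];\X_p)$. The same lemma and dominated convergence give the continuity of $\nabla u$ in $L^1_T\cB$. This proves Theorem \ref{lwp}.

\appendix

\section{Ill-posedness: \texorpdfstring{$p=\infty$}{the endpoint}}

We prove Theorem \ref{ill}, with an auxiliary exponent $p\in(d,\infty)$ fixed throughout. We first show that a rapidly oscillating shear flow dies out and leaves a slowly varying momentum behind.

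\begin{lemma}\label{layer}
There is $\gamma>0$ with the following property. Let $g\in C_c^\infty$ with $\|g\|_\infty\leq\gamma$, and let
\[
m_0^N=Ng(x)\sin(Nx_1)\,e_2,\qquad t_N=N^{-2}\log^2N.
\]
For large $N$ the solution with data $(1,m_0^N)$ is smooth on $[0,t_N]$. As $N\to\infty$, we have $\rho(t_N)\to1$ in $L^\infty$ and $m(t_N)\to-\frac1{4\mu}\partial_2(g^2)e_2$ in $\M_p$.
\end{lemma}

\begin{proof}
Put $\mathsf e(t)=e^{-\mu N^2t}$ and $z=\mathsf e\,m_0^N$. For large $N$ and some $M=M(g)\geq1$,
\begin{gather*}
N^2|z|+N|\nabla z|+|\partial_tz|\les\gamma N^3\mathsf e,\\
N|\Div z|+|(\partial_t-\cA)z|+|z\cdot\nabla z|\leq MN^2\mathsf e.
\end{gather*}
The implicit constants in this proof do not depend on $g$. Let $w$ and $f$ be as in \eqref{veq}, and put $z'=u-w-z$. Then $z'(0)=0$ and
\[
\cL z'=f-\cL z,\qquad\cL z=a\,\partial_tz+(\partial_t-\cA)z+\rho\,(z+w+z')\cdot\nabla z.
\]
Define $Y(t)=M+\sup_{s\leq t}(\|z'\|_\infty+\sqrt s\,\|\nabla z'\|_\infty)$. Consider times $t\leq t_N$ up to which the solution is smooth, $|a|\leq\frac12$ and $Y\leq\sqrt N$. By \eqref{w} and \eqref{veq},
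\[
\|u\|_\infty+\|\Div u\|_\infty+\|f\|_{(p)}\les t^{-1/2}Y,\qquad\|a\|_\infty\les\sqrt t\,Y.
\]
It follows that
\[
\|\cL z\|_\infty\les N^2\mathsf e\,(1+N\sqrt t)(\gamma Y+M)\les\min\{N^2,t^{-1}\}(\gamma Y+M).
\]
Let $\tau=0$ if $t\leq N^{-2}$, and $\tau=t/2$ otherwise. On $[\tau,t]$ we have $\sqrt t\,|u|\les\gamma+\sqrt{Nt_N}$, so Proposition \ref{kernel} applies. By \eqref{duhamel} and \eqref{smooth},
\[
Y(t)\les Y(\tau)+(\gamma+t^{\frac12-\sigma})Y(t).
\]
For small $\gamma$ and large $N$ this gives $Y(t)\les Y(\tau)$. After $O(\log\log N)$ iterations we find $Y\leq M(\log N)^C$. This improves the assumed bounds on $Y$ and $a$. By Proposition \ref{apriori}, a smooth solution can be continued as long as $\rho^{\pm1}$ and $u$ are bounded, because a bounded momentum lies under $Ct^\beta$. So the bounds hold on $[0,t_N]$, and $\|a(t_N)\|_\infty\to0$.

Let $L$ denote quantities of the form $C_g(\log N)^C$, and measure remainders in $\|\cdot\|_{(p)}$. We have $m(t_N)=O(L)$. By \eqref{mom} and the bounds above,
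\[
m(t_N)=z(t_N)-\int_0^{t_N}(\partial_t-\cA)z\,dt-\int_0^{t_N}\Div(z\otimes z)\,dt+\Div O(L/N).
\]
The second integral equals
\[
\frac{1-\mathsf e(t_N)^2}{4\mu}\,(1-\cos2Nx_1)\,\partial_2(g^2)\,e_2.
\]
Its oscillating part, the first integral and $z(t_N)$ are combinations, with bounded coefficients, of fixed test functions multiplied by $e^{\pm iNx_1}$ or $e^{\pm2iNx_1}$. Such terms have the form $O(L/N)+\Div O(L/N)$. Therefore
\[
\big\|m(t_N)+\tfrac1{4\mu}\partial_2(g^2)e_2\big\|_{\M_p}\leq L\sum_{j\geq-1}2^{j(-1+d/p)}\min\{1,2^j/N\}\to0.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{ill}]
Take a nonzero $\theta\in C_c^\infty$ supported in $\{1<|x|<2,\ d\,x_2^2>|x|^2\}$. The kernel of $\partial_2^2\Delta^{-1}$ has a fixed sign on this set, so $c_0:=\partial_2^2\Delta^{-1}(\theta^2)(0)\neq0$. For small $\delta>0$ and large $k$ put
\[
g=\Big(\frac{4\mu\delta}k\Big)^{1/2}\sum_{j=1}^k\theta(4^jx),\qquad h=\frac{g^2}{4\mu}=\frac\delta k\sum_{j=1}^k\theta^2(4^jx),\qquad m_*=-\partial_2h\,e_2.
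\]
By scaling,
\[
\|m_*\|_{\dot B^{-1+d/p}_{p,1}}\les\delta,\qquad\partial_2^2\Delta^{-1}h(0)=c_0\delta,\qquad\|h\|_{L^1}+\|g\|_\infty^2\les\delta/k.
\]

Let $T=\min\{\delta^2,\varepsilon/2\}$. The construction of Section \ref{seclag} applies to the data $(1,m_*)$ on $[0,T]$, with $r=C\delta$. Call the resulting density $\rho_*$. By \eqref{N}, $\|\nabla(\bar u-e^{t\cA}m_*)\|_{L^1_T\cB}\les\delta^2$. Hence
\[
J(T)=1+\int_0^T\Div e^{t\cA}m_*\,dt+O(\delta^2)=1+\nu^{-1}(1-e^{\nu T\Delta})\partial_2^2\Delta^{-1}h+O(\delta^2),
\]
uniformly in $y$, $k$ and $T$. Moreover $|e^{\nu T\Delta}\partial_2^2\Delta^{-1}h|\leq C_T\|h\|_{L^1}$, which tends to $0$ as $k\to\infty$. The function $\rho_*(T)$ is continuous and takes the value $1/J(T,0)$. So we can fix $\delta$, independently of $\varepsilon$, such that for all large $k$
\[
\|\rho_*(T)-1\|_\infty>c:=\frac{|c_0|\delta}{2\nu}.
\]
We take $\delta$ so small that \eqref{time} also holds for $m_*$ and $T$.

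Now apply Lemma \ref{layer} to $g$, and then Theorem \ref{rough}(iii) from time $t_N$. The solutions with data $(1,m_0^N)$ satisfy $\rho(t_N+T)\to\rho_*(T)$ in $L^1_{\rm loc}$. They are smooth on $[0,t_N+T]$ by Proposition \ref{apriori}. For large $N$ we thus have $t_N+T<\varepsilon$ and $\|\rho(t_N+T)-1\|_\infty\geq c$.

It remains to estimate the data. The blocks with $2^j\sim N$ contribute at most $C\|g\|_\infty$ to $\|m_0^N\|_{\dot B^{-1}_{\infty,1}}$. The other blocks contribute $o(1)$ as $N\to\infty$, because $\hat g$ decays rapidly and $|\xi|^{-1}$ is locally integrable for $d\geq2$. Choosing first $k$ and then $N$ large, we get $\|m_0^N\|_{\dot B^{-1}_{\infty,1}}\leq\varepsilon$.
\end{proof}

\footnotesize
\begin{thebibliography}{99}

\bibitem{AL} Avellaneda, M., Lin, F.-H.: Compactness methods in the theory of homogenization. Comm. Pure Appl. Math. {\bf 40}, 803--847 (1987).

\bibitem{BCD} Bahouri, H., Chemin, J.-Y., Danchin, R.: Fourier Analysis and Nonlinear Partial Differential Equations. Springer, Heidelberg (2011).

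\bibitem{BP} Bourgain, J., Pavlovi\'c, N.: Ill-posedness of the Navier-Stokes equations in a critical space in 3D. J. Funct. Anal. {\bf 255}, 2233--2247 (2008).

\bibitem{CMZ} Chen, Q., Miao, C., Zhang, Z.: On the ill-posedness of the compressible Navier-Stokes equations in the critical Besov spaces. Rev. Mat. Iberoam. {\bf 31}, 1375--1402 (2015).

\bibitem{CD} Crippa, G., De Lellis, C.: Estimates and regularity results for the DiPerna-Lions flow. J. Reine Angew. Math. {\bf 616}, 15--46 (2008).

\bibitem{DG} Da Prato, G., Grisvard, P.: Sommes d'op\'erateurs lin\'eaires et \'equations diff\'erentielles op\'erationnelles. J. Math. Pures Appl. {\bf 54}, 305--387 (1975).

\bibitem{D2001} Danchin, R.: Local theory in critical spaces for compressible viscous and heat-conductive gases. Comm. Partial Differential Equations {\bf 26}, 1183--1233 (2001).

\bibitem{D2005} Danchin, R.: On the uniqueness in critical spaces for compressible Navier-Stokes equations. NoDEA {\bf 12}, 111--128 (2005).

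\bibitem{D2014} Danchin, R.: A Lagrangian approach for the compressible Navier-Stokes equations. Ann. Inst. Fourier {\bf 64}, 753--791 (2014).

\bibitem{D2026} Danchin, R.: The one-dimensional compressible Navier-Stokes equations in critical regularity spaces. arXiv:2603.15211.

\bibitem{DFP} Danchin, R., Fanelli, F., Paicu, M.: A well-posedness result for viscous compressible fluids with only bounded density. Anal. PDE {\bf 13}, 275--316 (2020).

\bibitem{DM} Danchin, R., Mucha, P.B.: Compressible Navier-Stokes equations with ripped density. Comm. Pure Appl. Math. {\bf 76}, 3437--3492 (2023).

\bibitem{DL} DiPerna, R.J., Lions, P.-L.: Ordinary differential equations, transport theory and Sobolev spaces. Invent. Math. {\bf 98}, 511--547 (1989).

\bibitem{DLLY} Dong, Q., Li, M., Li, Y., Yang, M.: On the stability of the solutions to compressible Navier-Stokes equations. arXiv:2609.22749.

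\bibitem{GSY} Guo, Z., Song, Z., Yang, M.: Global well-posedness for the 3D compressible Navier-Stokes equations in optimal Besov space. arXiv:2509.17005.

\bibitem{GYZ} Guo, Z., Yang, M., Zhang, Z.: On the well-posedness of the compressible Navier-Stokes equations. arXiv:2409.01031.

\bibitem{Has} Haspot, B.: Existence of global strong solutions in critical spaces for barotropic viscous fluids. Arch. Ration. Mech. Anal. {\bf 202}, 427--460 (2011).

\bibitem{H1995} Hoff, D.: Global solutions of the Navier-Stokes equations for multidimensional compressible flow with discontinuous initial data. J. Differential Equations {\bf 120}, 215--254 (1995).

\bibitem{H2006} Hoff, D.: Uniqueness of weak solutions of the Navier-Stokes equations of multidimensional, compressible flow. SIAM J. Math. Anal. {\bf 37}, 1742--1760 (2006).

\bibitem{IO} Iwabuchi, T., Ogawa, T.: Ill-posedness for the compressible Navier-Stokes equations under barotropic condition in limiting Besov spaces. J. Math. Soc. Japan {\bf 74}, 353--394 (2022).

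\bibitem{L} Lions, P.-L.: Mathematical Topics in Fluid Mechanics, Vol. 2: Compressible Models. Oxford University Press (1998).

\bibitem{MN} McIntosh, A., Nahmod, A.: Heat kernel estimates and functional calculi of $-b\Delta$. Math. Scand. {\bf 87}, 287--319 (2000).

\bibitem{PV} Pescatore, L., Violini, A.: Uniqueness of solutions to the 2D compressible Navier-Stokes equations for bounded densities. arXiv:2610.18178.

\bibitem{Sz} Szlenk, M.: Weak solutions for the Stokes system for compressible fluids with general pressure. J. Differential Equations {\bf 312}, 317--346 (2022).

\bibitem{Tao} Tao, T.: Global well-posedness of the Benjamin-Ono equation in $H^1(\mathbb R)$. J. Hyperbolic Differ. Equ. {\bf 1}, 27--49 (2004).

\bibitem{W} Wang, B.: Ill-posedness for the Navier-Stokes equations in critical Besov spaces $\dot B^{-1}_{\infty,q}$. Adv. Math. {\bf 268}, 350--372 (2015).

\bibitem{Y} Yudovich, V.I.: Non-stationary flows of an ideal incompressible fluid. Zh. Vychisl. Mat. Mat. Fiz. {\bf 3}, 1032--1066 (1963).

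\end{thebibliography}
\end{document}
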